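\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dimH}{dim_H}
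\DeclareMathOperator{\dimA}{dim_A}

\title{Tangents, slices and Hausdorff measure of self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that strongly separated, dominated planar self-affine sets of affinity dimension $s>1$ typically have positive and finite $s$-dimensional Hausdorff measure. This holds for almost every translation vector if the matrices have norm less than $1/2$, and for every translation vector if the matrices act on the projective line without overlaps. The second case includes an open set of strongly irreducible systems, which answers a question of B\'ar\'any, K\"aenm\"aki and Yu. In both cases all weak tangents have uniformly bounded $s$-dimensional measure, all slices in the strongly contracted directions have uniformly bounded $(s-1)$-dimensional measure, and the projections along these directions have dense interior. The main step is to show that the projections of the natural measures have H\"older continuous densities.
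\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once the dimension $s$ of a set is known, the next question is whether its $s$-dimensional Hausdorff measure is positive and finite. This is the hypothesis under which the density theorems apply and give information about tangents. Strongly separated self-similar sets always satisfy it \cite{Hut}.

Self-affine carpets usually do not. A Bedford--McMullen carpet with non-uniform fibres has infinite measure in its dimension \cite{Per}. K\"aenm\"aki and Rutar \cite{KR} showed that almost every point of a Gatzouras--Lalley carpet has a tangent which attains the Assouad dimension, and so is in general larger than the carpet itself. They trace this to the slices: the tangents resemble products of a projection with a slice, and carpets have exceptionally large slices.

These large slices come from the alignment of cylinders in columns. In this paper we show that typical dominated self-affine sets of dimension greater than one behave in the opposite way. They have positive and finite Hausdorff measure, and none of their tangents is exceptionally large, even at the level of measure.

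We first recall the definitions and what is known. The results are stated in Section~\ref{ss:results}.

\subsection{Hausdorff measure of self-affine sets}
Let $\II=\{1,\dots,N\}$, and let $\mathbf A=(A_i)_{i\in\II}$ be invertible $2\times2$ matrices with $\rho=\max_i\|A_i\|<1$. For $b=(b_i)_{i\in\II}\in\R^{2N}$, the maps $T_i(x)=A_ix+b_i$ have an attractor $K=K_b$. The \emph{strong separation condition} (SSC) holds if the sets $T_i(K)$ are disjoint. This is an open condition. For a word $u=u_1\cdots u_k$, write $\alpha_1(u)\ge\alpha_2(u)$ for the singular values of $A_u=A_{u_1}\cdots A_{u_k}$. We only consider tuples whose \emph{affinity dimension} $s$ lies in $(1,2)$, in which case $s$ is determined by
\[
 \lim_{k\to\infty}\frac1k\log\sum_{u\in\II^k}\alpha_1(u)\alpha_2(u)^{s-1}=0.
\]

The tuple $\mathbf A$ is \emph{dominated} if $\alpha_2(u)/\alpha_1(u)$ decays uniformly exponentially in the length of $u$. By \cite{BG}, this is equivalent to the existence of a \emph{multicone}: a finite union of closed intervals $\mathcal C\subsetneq\mathbb{RP}^1$ which each transpose $A_i^\top$ maps into the interior of $\mathcal C$. We call $\mathbf A$ \emph{projectively separated} if $\mathcal C$ can be chosen so that the sets $A_i^\top\mathcal C$ are disjoint, and then we always make such a choice. After a rotation of the plane, $\mathcal C$ consists of the lines spanned by $(1,\theta)$ with $\theta$ in a compact set $J\subset\R$. We write
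\[
 \eta_\theta(x_1,x_2)=x_1+\theta x_2 .
\]
The kernels of the maps $\eta_\theta$ with $\theta\in J$ include all the limiting directions of strongest contraction.

The dimension of $K$ is well understood. If $\rho<1/2$, then $\dimH K_b=s$ for almost every $b$, by Falconer \cite{F88} and Solomyak \cite{Sol}. B\'ar\'any, Hochman and Rapaport \cite{BHR} proved the same equality for all strongly irreducible systems with the SSC. See \cite{LPZ} for the recent extension to higher dimensions and \cite{BKK} for the dimensions of projections.

Much less is known about the measure $\HH^s(K)$. The problem of finding conditions under which it is positive and finite was posed by Falconer \cite[\S2]{F92}. For dominated tuples finiteness is easy, so the problem is positivity. B\'ar\'any, K\"aenm\"aki and Yu \cite{BKY} solved it for dominated irreducible systems with the SSC and dimension at most one, where positivity is equivalent to Ahlfors regularity. They showed that such sets are never Ahlfors regular when $s>1$, and asked the following.

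\begin{question}[\cite{BKY}]\label{q:bky}
Can a strictly affine, strongly irreducible planar self-affine set with the SSC and dimension $s>1$ have $\HH^s(K)>0$?
\end{question}

Positivity is tied to the boundedness of projected densities. This was observed in a special case by Przytycki and Urba\'nski \cite{PU}. B\'ar\'any \cite{Bar} proved that the two properties are equivalent for dominated systems under a separation condition, and gave examples of both zero and positive measure. The difficulty is to bound the densities. The transversality method gives square integrable densities in dimension greater than one, but bounded densities only in dimension greater than two \cite{PS}. For homogeneous self-similar measures, Shmerkin's theorem \cite{Shm} reaches $L^q$ for all finite $q$. Here we need $L^\infty$, uniformly in the direction, for measures with no convolution structure.

\subsection{Main results}\label{ss:results}
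Our first result upgrades Falconer's theorem from dimension to measure. It needs no irreducibility, so it applies in particular to the diagonal matrices of Gatzouras--Lalley carpets.

\begin{itheorem}\label{it:typical}
Let $\mathbf A$ be dominated, with $\max_i\|A_i\|<1/2$ and affinity dimension $1<s<2$. Then for Lebesgue almost every $b$ for which the SSC holds,
\[
 0<\HH^s(K_b)<\infty .
\]
\end{itheorem}

Our second result has no exceptional parameters and no norm restriction.

\begin{itheorem}\label{it:all}
Let $\mathbf A$ be projectively separated, with affinity dimension $1<s<2$. Then $0<\HH^s(K_b)<\infty$ for every $b$ for which the SSC holds.
\end{itheorem}

\begin{remark}
The hypotheses of Theorem~\ref{it:all} hold for
\[
 A_\pm=\begin{pmatrix}2/3&\pm1/6\\0&1/6\end{pmatrix},\qquad b_\pm=(0,\pm1),
\]
with $J=[-1/2,1/2]$ and $s=1+\log(4/3)/\log 6$. They persist under small perturbations of all the entries, and an open dense set of these perturbations is strongly irreducible. So the answer to Question~\ref{q:bky} is yes.
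\end{remark}

Both theorems come with a description of the slices and tangents. Recall that a \emph{weak tangent} of $K$ is a Hausdorff limit of sets $r_j^{-1}(K-x_j)\cap B(0,1)$ with $x_j\in K$ and $r_j\to0$. The collection of weak tangents is $\Tan(K)$, and those obtained with $x_j=x$ form $\Tan(K,x)$.

\begin{itheorem}\label{it:fine}
For almost every $K$ as in Theorem~\ref{it:typical}, and for every $K$ as in Theorem~\ref{it:all}, there are a constant $C$ and a H\"older continuous function $f\colon J\times\R\to[0,\infty)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $\theta\in J$, the open set $\{y:f(\theta,y)>0\}$ is a dense subset of $\eta_\theta(K)$.
\item For every $\theta\in J$ and $y\in\R$,
\[
 C^{-1}f(\theta,y)\le\HH^{s-1}\bigl(K\cap\eta_\theta^{-1}(y)\bigr)\le C.
\]
\item Every $F\in\Tan(K)$ has $\HH^s(F)\le C$. For $\HH^s$-almost every $x\in K$, some $F\in\Tan(K,x)$ has $\HH^s(F)>0$.
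\end{enumerate}
\end{itheorem}

The Assouad dimension is the largest dimension of a weak tangent \cite{KOR}, so (iii) implies that $\dimA K=s$ and that almost every point has a tangent of this dimension. The relation between slices and tangents of dominated self-affine sets was established at the level of dimension in \cite{BKY,AR}.

\begin{remark}
The exceptional set in Theorem~\ref{it:typical} cannot be removed, since a Bedford--McMullen carpet with non-uniform fibres has Hausdorff dimension less than $s$. Irreducibility alone does not suffice for Theorem~\ref{it:fine} either: an irreducible example with $\dimA K>\dimH K$ is given in \cite{BKY}.
\end{remark}

\subsection{Brief outline and notation}
We decompose the projected measures by frequency and show that the pieces decay exponentially in $L^\infty$. If they do not, then there is a \emph{resonant line}, along which the contributions of exponentially many cylinders add up with almost no cancellation.

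Section~\ref{s:prelim} contains the preliminaries. In Section~\ref{s:rigid} we show that resonance is rigid. A typical point of $K$ on a resonant line sees, at most scales, several cylinders whose contributions are in phase. A change of the direction or of the translations by a fraction of a wavelength destroys this unless it satisfies certain linear constraints. So the address of the point restricts these parameters, one digit at a time. In Section~\ref{s:absence} we show that there are too few addresses to allow this. The main theorems are deduced in Section~\ref{s:geometry}.

The argument in Section~\ref{s:rigid} is a spatially localized form of the Erd\H{o}s--Kahane argument; see \cite{PSS}. The majorant which measures cancellation is modelled on the cones in Dolgopyat's method \cite{Dol}. The idea of comparing two nearby exceptional parameters appears in work of Wu \cite{Wu} on dimensions of projections. The last step of Section~\ref{ss:typical} is a variant of the exponential separation of typical parameters used by Hochman \cite{Hoc}.

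We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The constants $C,c>0$ may change from line to line. Unless a subscript says otherwise, they depend only on the data fixed in Section~\ref{s:prelim}. The length of a word $u$ is $|u|$, its parent is $u^-$, and the longest common prefix of $u$ and $v$ is $u\wedge v$.

\subsection{Further work}
We do not know a checkable condition which covers overlapping projective actions.

\begin{question}
Let $\mathbf A$ be dominated with $1<s<2$. Suppose that $A_u$ and $A_v$ have different strongly contracted eigendirections whenever $uv\ne vu$. Does the SSC imply that $\HH^s(K)>0$?
\end{question}

It would also be interesting to know whether $\HH^s(K_b)=0$ for almost every $b$ for which the SSC fails, and what happens without domination or in higher dimensions.

\section{Dominated systems and their projections}\label{s:prelim}

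Fix a dominated tuple $\mathbf A$, a set of slopes $J$ as above, and a compact set $B\subset\R^{2N}$ of translation vectors for which the SSC holds. Let $\Omega=\II^{\N}$, and fix a point $\omega_0\in\Omega$. The coding map
\[
 \pi_b(\omega)=\sum_{k\ge0}A_{\omega_1\cdots\omega_k}b_{\omega_{k+1}}
\]
is linear in $b$.

\subsection{Slopes and stopping words}
For $\theta\in J$, define $r_u(\theta)\neq0$ and $g_u(\theta)\in J$ by
\[
 A_u^\top(1,\theta)=r_u(\theta)\,(1,g_u(\theta)).
\]
Then $g_{uv}=g_v\circ g_u$, $r_{uv}=r_u\cdot(r_v\circ g_u)$, and
\begin{equation}\label{e:equiv}
 \eta_\theta(T_ux)=\eta_\theta(T_u0)+r_u(\theta)\,\eta_{g_u(\theta)}(x).
\end{equation}
We identify $(\theta,y)$ with the line $\eta_\theta^{-1}(y)$. Its preimage under $T_u$ is then the line
\[
 T_u^{-1}(\theta,y)=\Bigl(g_u(\theta),\frac{y-\eta_\theta(T_u0)}{r_u(\theta)}\Bigr).
\]

It is a standard property of multicones that $|A_u^\top\xi|\approx\alpha_1(u)|\xi|$ for all $\xi$ with direction in $\mathcal C$; see \cite{BM} or \cite[\S3]{AR}. Hence $|r_u(\theta)|\approx\alpha_1(u)$, and so $\alpha_j(uv)\approx\alpha_j(u)\alpha_j(v)$ for $j=1,2$. Directly from the definitions,
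\begin{equation}\label{e:dist}
 \frac{r_u(\theta')}{r_u(\theta)}=1+O(|\theta-\theta'|),\qquad
 g_u(\theta)-g_u(\theta')=\frac{(\theta-\theta')\det A_u}{r_u(\theta)r_u(\theta')}.
\end{equation}

For an integer $t\ge1$ let
\[
 \WW_t=\{u:\alpha_1(u)\le e^{-t}<\alpha_1(u^-)\},
\]
and let $\WW_0=\{\varnothing\}$. We refer to $t$ as a \emph{time}. For $u\in\WW_n$ and $t\le n$, we write $u=u_{(t)}u^{(t)}$ with $u_{(t)}\in\WW_t$. Then $\alpha_1(u^{(t)})\approx e^{t-n}$.

\subsection{Adapted measures}
A family $(\mu_\theta)_{\theta\in J}$ of fully supported probability measures on $\Omega$ is \emph{adapted} if there is $\sigma>0$ such that
\begin{equation}\label{e:adapted}
 \mu_\theta[uv]=\mu_\theta[u]\,\mu_{g_u(\theta)}[v],\qquad
 \mu_{\theta'}\le e^{C|\theta-\theta'|}\mu_\theta,\qquad
 \mu_\theta[u]\lesssim\alpha_1(u)^{1+\sigma}.
\end{equation}
The main example is a version of the K\"aenm\"aki measure \cite{Kae}.

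\begin{lemma}\label{l:natural}
If $1<s<2$, then there is an adapted family with $\mu_\theta[u]\approx\alpha_1(u)\alpha_2(u)^{s-1}$.
\end{lemma}

\begin{proof}
Let $q_u(\theta)=|r_u(\theta)|^{2-s}|\det A_u|^{s-1}$, so that $q_u\approx\alpha_1(u)\alpha_2(u)^{s-1}$. The sums $\sum_{|u|=k}q_u$ are multiplicative in $k$ up to a constant and have growth rate zero. Hence they are $\approx1$. By \eqref{e:dist} they are uniformly Lipschitz. So their Ces\`aro averages have a uniformly convergent subsequence. Its limit $H$ is Lipschitz and positive, and it satisfies $H=\sum_iq_i\cdot(H\circ g_i)$. Put $\mu_\theta[u]=q_u(\theta)H(g_u(\theta))/H(\theta)$. Then \eqref{e:adapted} holds with $\sigma=s-1$.
\end{proof}

Until the end of Section~\ref{s:absence} we fix any adapted family. We write $\mu$ for one of its members, so that $\mu_\theta\approx\mu$ and $\mu[uv]\approx\mu[u]\mu[v]$. The \emph{mass} of a set of words $\mathcal U$ is $\mu(\mathcal U)=\sum_{u\in\mathcal U}\mu[u]$. Let $\nu_{b,\theta}$ be the image of $\mu_\theta$ under $\eta_\theta\circ\pi_b$, and let
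\[
 Z_t(b)=\sup_{\theta\in J,\;y\in\R}\nu_{b,\theta}\bigl([y-e^{-t},y+e^{-t}]\bigr).
\]
If $u\in\WW_t$ and $R\ge1$, then \eqref{e:equiv} gives
\begin{equation}\label{e:tube}
 \mu\bigl(\{w:uw\in\WW_{t+k},\ \dist(y,\eta_\theta(T_{uw}K))\le Re^{-t-k}\}\bigr)\lesssim RZ_k(b).
\end{equation}
Indeed, the sets $\eta_{g_u(\theta)}(T_wK)$ all lie in one interval of length $O(Re^{-k})$. Two applications of \eqref{e:tube} give $Z_{t+k}\lesssim Z_tZ_k$. Since also $Z_t\gtrsim e^{-t}$, the limit
\[
 \beta(b)=-\lim_{t\to\infty}t^{-1}\log Z_t(b)
\]
exists and lies in $[0,1]$.

\subsection{Tripods and transversality}
Let $j_0$ be a large integer, which is fixed in the next lemma. A \emph{tripod} is a triple $(w_0,w_1,w_2)$ of distinct words of equal length such that $|w_0\wedge w_2|\ge|w_0\wedge w_1|+j_0$.

Any set of more than $N^{j_0}$ words of equal length contains a tripod. To see this, let $q$ be their longest common prefix. Two of the words agree in the first $|q|+j_0$ letters, and a third differs from these two in position $|q|+1$.

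To a tripod we attach the functions
\[
 \Phi_a(b,\theta)=\eta_\theta\bigl(\pi_b(w_a\omega_0)-\pi_b(w_0\omega_0)\bigr),\qquad a=1,2,
\]
and the words $q_a=w_0\wedge w_a$. Both functions vanish when the three points lie on a level set of $\eta_\theta$. The next lemma says that these are two independent conditions on $(b,\theta)$.

\begin{lemma}\label{l:tripod}
There are $j_0$ and $c_1>0$ with the following property. Let $(b,\theta)\in B\times J$, and suppose that a tripod satisfies $|\Phi_a(b,\theta)|\le c_1\alpha_2(q_2)$ for $a=1,2$. Then $|\partial_\theta\Phi_a|\approx\alpha_2(q_a)$ at $(b,\theta)$. If $\rho<1/2$, then at this point also
\begin{equation}\label{e:minor}
 |\partial_\theta\Phi_1\,\nabla_b\Phi_2-\partial_\theta\Phi_2\,\nabla_b\Phi_1|\gtrsim\alpha_2(q_2)^2.\end{equation}
\end{lemma}

\begin{proof}
Write $\pi_b(w_a\omega_0)-\pi_b(w_0\omega_0)=A_{q_a}L(b)$. Here $L(b)=\pi_b(\omega)-\pi_b(\omega')$, and $\omega,\omega'$ begin with different letters $i,j$. The SSC gives $|L(b)|\approx1$. Moreover,
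\[
 A_{q_a}L(b)=\partial_\theta\Phi_a\cdot(-\theta,1)+\Phi_a\cdot(1,0).
\]
We have $|A_{q_a}^{-1}(-\theta,1)|=|A_{q_a}^\top(1,\theta)|/|\det A_{q_a}|\approx1/\alpha_2(q_a)$, and $|A_{q_a}^{-1}(1,0)|\le1/\alpha_2(q_a)$. The first claim follows if $c_1$ is small.

Now suppose that $\rho<1/2$. We use the transversality estimate of \cite{F88,Sol}. Given a unit vector $\xi$, let $b'$ have $b'_i=\xi$, $b'_j=-\xi$, and all other entries zero. Then $\xi\cdot L(b')\ge2-2\rho/(1-\rho)>0$. Since $\Phi_a=r_{q_a}(\theta)\,\eta_{g_{q_a}(\theta)}(L(b))$, it follows that $|\nabla_b\Phi_a|\approx\alpha_1(q_a)$. The two terms in \eqref{e:minor} therefore have sizes comparable to $\alpha_2(q_1)\alpha_1(q_2)$ and $\alpha_2(q_2)\alpha_1(q_1)$. By domination, the second term is less than half of the first if $j_0$ is large.
\end{proof}

\subsection{Frequency decomposition}
Let $\chi$ be a real, even Schwartz function such that $\widehat\chi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
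\[
 \psi(z)=\chi(z)-e^{-1}\chi(z/e),\qquad \psi_n(y)=e^n\psi(e^ny).
\]
Every measure then decomposes as $\nu=\nu*\chi+\sum_{n\ge1}\nu*\psi_n$. We call $b$ \emph{smooth} if
\[
 Y_n(b)=\sup_{\theta\in J}\|\nu_{b,\theta}*\psi_n\|_\infty
\]
decays exponentially in $n$.

\begin{lemma}\label{l:nonsmooth}
If $b\in B$ is not smooth, then $\limsup_n n^{-1}\log Y_n(b)\ge1-\beta(b)$.
\end{lemma}

\begin{proof}
If $\beta(b)=1$, this is the definition. In general, majorize the indicator of $[-1,1]$ by a Schwartz function with spectrum in $[-1,1]$. This gives $e^nZ_n(b)\lesssim1+\sum_{k\le n}Y_k(b)$, which implies the claim when $\beta(b)<1$.
\end{proof}

We measure oscillations locally, using the Hilbert norm
\[
 \|F\|^2=\int_\R F(z)^2(1+\kappa^2z^2)^{-3}\,dz
\]
with a small constant $\kappa\in(0,1]$. Let $\tau_aF(z)=F(z-a)$. Let $\mathcal F$ be the space of real Schwartz functions with spectrum in $\{1/e\le|\xi|\le2\}$, which contains $\psi$.

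\begin{lemma}\label{l:band}
There are $\kappa,a_0>0$ and $\rho'<1$ such that the following hold for all $F\in\mathcal F$.
\begin{enumerate}[label=(\roman*)]
\item $\rho\|\tau_aF\|\le\rho'\|F\|$ and $\|\tau_aF-F\|\lesssim|a|\|F\|$ for $|a|\le1$.
\item $|F(0)|\lesssim\|F\|$.
\item $\|\tau_aF-\lambda F\|\gtrsim|a|\|F\|$ for $|a|\le a_0$ and all $\lambda\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithmic derivative of the weight is at most $3\kappa$ in absolute value, so $\|\tau_a\|\le e^{2\kappa|a|}$. Also $\|\tau_a\|\le3(1+a^2)^{3/2}$, so convolution with a fixed Schwartz function is bounded uniformly in $\kappa$. On $\mathcal F$, the identity, differentiation and its inverse are all convolutions of this kind. Hence $\|F'\|\approx\|F\|$ and $\|F''\|\lesssim\|F\|$, uniformly in $\kappa$. Integration by parts gives $|\langle F,F'\rangle|\le2\kappa\|F\|^2$.

Now fix $\kappa$ small. Then (i) holds, and the distance from $F'$ to $\R F$ is $\gtrsim\|F\|$. Since $\tau_aF=F-aF'+O(a^2\|F\|)$, this gives (iii). Finally, (ii) follows by writing $F$ as a convolution and using the Cauchy--Schwarz inequality.
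\end{proof}

With $\kappa$ fixed, we also have
\begin{equation}\label{e:decay}
 \|\tau_a\psi\|+\|\tau_a\psi'\|\lesssim(1+|a|)^{-3}\qquad\text{for all }a\in\R.
\end{equation}

\section{Rigidity of resonant lines}\label{s:rigid}

A \emph{resonant family} consists of an infinite set of integers $n$, non-empty sets $B_n\subset B$, and for each $n$ and each $b\in B_n$ a line $(\theta_b,y_b)\in J\times\R$, such that
\begin{equation}\label{e:resonant}
 Z_t(b)=e^{-\beta(b)t+o(t)},\qquad
 |\nu_{b,\theta_b}*\psi_n(y_b)|\ge e^{(1-\beta(b))n-o(n)}.
\end{equation}
Here and below, error terms $o(\cdot)$ are uniform in $b$. This section is devoted to the following proposition.

\begin{proposition}\label{p:rigid}
Consider a resonant family in one of the following two cases.
\begin{enumerate}[label=(\Roman*)]
\item All the sets $B_n$ are the same singleton. Put $d=0$.
\item $\rho<1/2$. Put $d=2N-1$.
\end{enumerate}
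For every $\eps\in(0,1/10)$ and all large $n$ in the family, there are sets $\TT_b\subset\WW_n$, $b\in B_n$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\mu(\TT_b)\ge e^{-\beta(b)n-\eps n}$.
\item $|\eta_{\theta_b}(\pi_b(u\omega_0))-y_b|\le e^{\eps n-n}$ for all $u\in\TT_b$.
\item For every $0\le t\le n$ and every word $v$, the set
\[
 \{(b,g_{u_{(t)}}(\theta_b)):b\in B_n,\ u\in\TT_b,\ u^{(t)}=v\}\subset\R^{2N+1}
\]
can be covered by $e^{d(n-t)+C\eps n}$ balls of radius $e^{t-n}$. The constant $C$ does not depend on $\eps$.
\end{enumerate}
\end{proposition}

We fix $\eps$. The proof uses large integers $k,k_0,k_1,k_2$, chosen in this order, after which $n\to\infty$. We first build a random word which follows the oscillation and meets very little cancellation. We then compare two such words with a common tail, and finally we count.

\subsection{A random word}
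Fix $n$ and $b\in B_n$, and write $(\theta,y)=(\theta_b,y_b)$ and $\beta=\beta(b)$. The position of a point relative to the line, in wavelengths, is
\[
 \varphi(\omega)=e^n\bigl(\eta_\theta(\pi_b\omega)-y\bigr).
\]
For a word $u$ and a continuous function $h\colon\Omega\to\R$, put
\[
 F_u^h=\mu_\theta[u]\int\tau_{\varphi(u\omega)+h(\omega)}\psi\;d\mu_{g_u(\theta)}(\omega)\in\mathcal F,\qquad
 U_u=\int_{[u]}\frac{d\mu_\theta}{(1+|\varphi|)^2}.
\]
Write $F_u=F_u^0$. Thus $F_u$ is the contribution of $[u]$ to the oscillation near the line, and $F_u=\sum_iF_{ui}$.

Let $[h]$ be the Lipschitz constant of $h$ in the metric $\rho^{|\omega\wedge\omega'|}$. The sensitivity of $F_u$ to perturbations is
\[
 L_u=\sup\bigl\{\|F_u^h-F_u\|/[h]:h(\omega_0)=0,\ 0<[h]\le1\bigr\}.
\]
By \eqref{e:decay}, $\|F_u\|+L_u\lesssim U_u$. With a small constant $c_0$, define
\[
 M_u=\max\bigl\{\|F_u\|,\ c_0L_u,\ (e^n\alpha_1(u))^{-\eps}U_u\bigr\}>0,\qquad G_u=F_u/M_u,
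\]
and
\[
 \PP(i\mid u)=\frac{M_{ui}}{\sum_jM_{uj}},\qquad \loss(u)=\log\frac{\sum_jM_{uj}}{M_u}.
\]

\begin{lemma}\label{l:loss}
If $c_0$ is small enough, then $\loss(u)\ge0$ for all $u$. If moreover $\loss(u)$ is smaller than a positive constant depending on $\eps$, then $\|G_u\|=1$ and
\[
 \sum_i\PP(i\mid u)\|G_{ui}-G_u\|^2\le2\loss(u).
\]
\end{lemma}

\begin{proof}
Let $h$ be as in the definition of $L_u$. Write $h(i\omega)=a_i+h_i(\omega)$ with $a_i=h(i\omega_0)$. Then $|a_i|\le[h]$, $[h_i]\le\rho[h]$, and
\[
 F_u^h-F_u=\sum_i\Bigl(\tau_{a_i}(F_{ui}^{h_i}-F_{ui})+(\tau_{a_i}F_{ui}-F_{ui})\Bigr).
\]
By Lemma~\ref{l:band}(i), $L_u\le\sum_i(\rho'L_{ui}+C\|F_{ui}\|)$. So $c_0L_u\le\frac{1+\rho'}2\sum_iM_{ui}$ if $c_0$ is small. The third term in $M_u$ is at most $\rho^\eps\sum_iM_{ui}$, and the first is at most $\sum_iM_{ui}$.

Hence $\loss(u)\ge0$. If $\loss(u)$ is small, then the maximum defining $M_u$ must be attained by the first term, so $\|G_u\|=1$. We have $\sum_i\PP(i\mid u)G_{ui}=e^{-\loss(u)}G_u$ and $\|G_{ui}\|\le1$. So the sum in the statement is at most $2-2e^{-\loss(u)}$.
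\end{proof}

Run the transition probabilities $\PP(i\mid u)$ from the empty word until $\WW_n$ is reached. For $u\in\WW_n$, let $z_u=\varphi(u\omega_0)$, and let $S(u)$ be the sum of the losses of the proper prefixes of $u$. Since $\varphi$ varies by $O(1)$ on $[u]$,
\begin{equation}\label{e:prob}
 \PP(u)e^{S(u)}=\frac{M_u}{M_\varnothing}\lesssim\frac{\mu[u]}{M_\varnothing(1+|z_u|)^2}.
\end{equation}
Now $F_\varnothing(0)=e^{-n}\nu_{b,\theta}*\psi_n(y)$. So \eqref{e:resonant} and Lemma~\ref{l:band}(ii) give
\begin{equation}\label{e:root}
 M_\varnothing\ge e^{-\beta n-o(n)}.
\end{equation}
Choose numbers $\delta_n\ge n^{-1/3}$, independent of $b$ and tending to zero, such that $Z_n(b)/M_\varnothing\le e^{\delta_n^2n}$. The words with $z_u$ in a given unit interval have mass $\lesssim Z_n(b)$. Summing \eqref{e:prob} and using Jensen's inequality, we obtain
\begin{equation}\label{e:small}
 \mathbb E\,S(u)\lesssim\delta_n^2n,\qquad
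 \PP(|z_u|>e^{\delta_nn})\lesssim e^{\delta_n^2n-\delta_nn}=o(1).
\end{equation}
Call $u\in\WW_n$ \emph{close} if $|z_u|\le e^{\delta_nn}$.

We next show that the random word has many choices at most times. This is where we use that $\sigma>0$. Let $p_0=N^{-j_0}/4$. Call a time $t\le(1-4\eps)n$ \emph{heavy} for $u\in\WW_n$ if $\PP(u_{(t+k)}\mid u_{(t)})>p_0$.

\begin{lemma}\label{l:branch}
If $k$ is large enough, then with probability $1-o(1)$ there are at most $\eps n$ heavy times.
\end{lemma}

\begin{proof}
Let $n'=\lfloor(1-\delta_n)n\rfloor$. If $u$ is close, then $\dist(y,\eta_\theta(T_{u_{(t)}}K))\le e^{-t}$ for all $t\le n'$.

Given $u_{(t)}$ with $t+k\le n'$, consider the blocks $w$ such that $u_{(t)}w\in\WW_{t+k}$ is a prefix of a close word. By \eqref{e:tube} their mass is $\lesssim Z_k$. At most $1/p_0$ of them have conditional probability greater than $p_0$, and each has mass $\lesssim e^{-(1+\sigma)k}$. If we multiply the masses of these particular blocks by $e^{\sigma k}$, the total is still $\lesssim Z_k+e^{-k}\lesssim Z_k$.

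Let $X_a(u)$ be the number of heavy times congruent to $a$ modulo $k$, where $0\le a<k$. Iterating the last estimate along this residue class gives
\[
 \sum_{u\text{ close}}\mu_\theta[u]e^{\sigma kX_a(u)}\le(CZ_k)^{\lfloor(n'-a)/k\rfloor}\le e^{-\beta n+\sigma\eps n/2}.
\]
The second inequality holds by \eqref{e:resonant} if $k$, and then $n$, are large. A word with more than $\eps n$ heavy times has $kX_a(u)\ge\eps n$ for some $a$. So the close words of this kind have mass $\lesssim ke^{-\beta n-\sigma\eps n/2}$. The lemma now follows from \eqref{e:prob}, \eqref{e:root} and \eqref{e:small}.
\end{proof}

Fix such a $k$, and choose $k_0$ so that always $|u_{(t+k)}|-|u_{(t)}|\le k_0$. Let $k_1\ge k_0$.

\begin{definition}
Let $t\le(1-4\eps)n$ and $q\in\WW_t$. A word $w\in\II^{k_1}$ is \emph{admissible after $q$} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\dist(y,\eta_\theta(T_{qw}K))\le e^{\delta_nn-n}$.
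\item $\loss(qw')\le\delta_n$ for every proper prefix $w'$ of $w$.
\item The probability that $q$ is followed by $w$ is at least $\eps N^{-k_1}$.
\item The probability that $q$ is followed by the first $k_0$ letters of $w$ is at most $p_0$.
\end{enumerate}
The time $t$ is \emph{good} for $u\in\WW_n$ if some tripod with $|w_0\wedge w_2|<k_0$ consists of words which are admissible after $u_{(t)}$. Otherwise $t$ is \emph{bad}. Let $\TT_b$ be the set of close words with at most $24\eps n$ bad times.
\end{definition}

By Lemma~\ref{l:loss}, conditions (b) and (c) imply for large $n$ that
\begin{equation}\label{e:coherent}
 \|G_q\|=1,\qquad\|G_{qw}-G_q\|\le k_1(2\delta_nN^{k_1}/\eps)^{1/2}=o(1).
\end{equation}
In other words, the admissible cylinders are all in phase.

\begin{lemma}\label{l:typical}
For large $n$, we have $\PP(\TT_b)\ge1/2$.
\end{lemma}

\begin{proof}
We count the expected number of times $t\le(1-4\eps)n$ at which the $k_1$ letters following $u_{(t)}$ are not admissible. By \eqref{e:small}, conditions (a) and (b) contribute $o(n)$; note that one large loss affects only $O(k_1)$ times. Condition (c) contributes at most $\eps n$. By Lemma~\ref{l:branch}, condition (d) contributes at most $\eps n+o(n)$. The total is at most $3\eps n$.

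Suppose that the words admissible after $u_{(t)}$ have total conditional probability at least $1/2$. By (d), they have at least $2N^{j_0}$ distinct prefixes of length $k_0$, so $t$ is good. Hence the expected number of bad times is at most $6\eps n$. Markov's inequality and \eqref{e:small} complete the proof.
\end{proof}

Together with \eqref{e:prob} and \eqref{e:root}, this proves (i) of Proposition~\ref{p:rigid}. Part (ii) holds because the words in $\TT_b$ are close.

\subsection{Comparing two resonant lines}
For $u\in\TT_b$ and $t\le n$, put
\[
 p_t=(b,g_{u_{(t)}}(\theta_b)),\qquad R_u=e^nr_u(\theta_b).
\]
Note that $|R_u|\approx1$. We mark with a prime the objects attached to a second pair $b'\in B_n$, $u'\in\TT_{b'}$.

Suppose that $p_t$ and $p'_t$ are within a fraction of a wavelength. Passing from one to the other then simply translates the contribution of each small cylinder. If the cylinders are in phase both before and after, these translations must agree. The next lemma makes this precise.

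\begin{lemma}\label{l:compare}
There is $\Delta_0>0$ with the following property. Let $t\le(1-4\eps)n$, and suppose that
\[
 u^{(t)}=u'^{(t)},\qquad|z_u-z'_{u'}|+|R_u-R'_{u'}|\le e^{-4\eps n},\qquad\Delta:=e^{n-t}|p_t-p_t'|\le\Delta_0.
\]
Suppose that the words of a tripod are admissible after both $u_{(t)}$ and $u'_{(t)}$. Then
\[
 e^{n-t}|\Phi_a(p'_t)-\Phi_a(p_t)|\lesssim\rho^{k_1}\Delta+o(1),\qquad a=1,2.
\]
Neither $\Delta_0$ nor the implicit constant depends on $k_0$ or $k_1$.
\end{lemma}

\begin{proof}
Write $q=u_{(t)}$, $q'=u'_{(t)}$, $v=u^{(t)}$, $p_t=(b,\vartheta)$ and $p'_t=(b',\vartheta')$. Let
\[
 R=e^nr_q(\theta_b)=R_u/r_v(\vartheta),
\]
and define $R'$ in the same way. Then $|R|\approx e^{n-t}$. Since $|\vartheta-\vartheta'|\lesssim e^{-4\eps n}$, it follows from \eqref{e:dist} that $R'/R=1+O(e^{-4\eps n})$. By \eqref{e:equiv},
\[
 \varphi(q\omega)=z_u+R\,\eta_\vartheta\bigl(\pi_b(\omega)-\pi_b(v\omega_0)\bigr),
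\]
and similarly for $\varphi'(q'\omega)$. Put
\[
 h(\omega)=R\,\eta_{\vartheta'}\bigl(\pi_{b'}(\omega)-\pi_{b'}(v\omega_0)\bigr)-R\,\eta_\vartheta\bigl(\pi_b(\omega)-\pi_b(v\omega_0)\bigr).
\]
Then $\sup|h|+[h]\lesssim\Delta$. Since $u$ is close,
\begin{align*}
 \varphi'(q'\omega)&=z'_{u'}+(R'/R)\bigl(\varphi(q\omega)-z_u+h(\omega)\bigr)\\
 &=\varphi(q\omega)+h(\omega)+O\bigl(e^{-3\eps n}(1+|\varphi(q\omega)|)\bigr).
\end{align*}
Moreover, $\mu_{\vartheta'}$ has density $1+O(e^{-4\eps n})$ with respect to $\mu_\vartheta$, by \eqref{e:adapted}.

Let $w$ be one of the three words, and write $h(w\omega)=a_w+h_w(\omega)$ with $a_w=h(w\omega_0)$. Then $[h_w]\lesssim\rho^{k_1}\Delta$. The preceding estimates and \eqref{e:decay} give
\[
 \Bigl\|\frac{\mu_{\theta_b}[q]}{\mu_{\theta_{b'}}[q']}F'_{q'w}-\tau_{a_w}F_{qw}^{h_w}\Bigr\|\lesssim e^{-3\eps n}U_{qw}\le e^{-2\eps n}M_{qw}.
\]
Also $\|F_{qw}^{h_w}-F_{qw}\|\le[h_w]L_{qw}\lesssim\rho^{k_1}\Delta M_{qw}$. Divide by $M_{qw}$. We find $\lambda_w>0$ such that
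\[
 \|\lambda_wG'_{q'w}-\tau_{a_w}G_{qw}\|\lesssim\rho^{k_1}\Delta+o(1).
\]
By \eqref{e:coherent}, both $G'_{q'w}$ and $G_{qw}$ have norm $1-o(1)$. So $\lambda_w\approx1$ if $\Delta_0$ is small. Using \eqref{e:coherent} again, we obtain
\[
 \|\lambda_wG'_{q'}-\tau_{a_w}G_q\|\lesssim\rho^{k_1}\Delta+o(1).
\]

Apply this to $w=w_a$ and to $w=w_0$, and eliminate $G'_{q'}$. This shows that the translate of $G_q$ by $a_{w_a}-a_{w_0}$ is within $O(\rho^{k_1}\Delta)+o(1)$ of a multiple of $G_q$. By Lemma~\ref{l:band}(iii),
\[
 |a_{w_a}-a_{w_0}|\lesssim\rho^{k_1}\Delta+o(1).
\]
Finally, $a_{w_a}-a_{w_0}=R\,(\Phi_a(p'_t)-\Phi_a(p_t))$.
\end{proof}

\subsection{Counting parameters}
\begin{proof}[Proof of Proposition~\ref{p:rigid}(iii)]
Fix a time $t_0$ and a word $v$. Consider all pairs $(b,u)$ with $u\in\TT_b$ and $u^{(t_0)}=v$. We may assume that $t_0\le(1-5\eps)n$, since otherwise the claim is trivial.

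For each pair, some residue class modulo $k_2$ contains at most $24\eps n/k_2$ bad times. Call the elements of this class in $[t_0,(1-4\eps)n]$ the \emph{grid times}. We sort the pairs according to the following data:
\begin{itemize}
\item the residue class and the set of bad grid times;
\item the suffix $u^{(t)}$ of $v$ at each grid time $t$, for which there are $O(1)$ choices;
\item a tripod which witnesses each good grid time;
\item the numbers $z_u$ and $R_u$, up to an error of $e^{-4\eps n}/2$.
\end{itemize}
There are at most $(CN^{3k_1})^{n/k_2}e^{8\eps n+o(n)}\le e^{9\eps n}$ classes if $k_2$ is large. So it suffices to treat one class.

Let $\varrho_t=\Delta_1e^{t-n}$, where $\Delta_1>0$ is small depending on $k_2$. At the last grid time, the points $p_t$ are trivially covered by $e^{C\eps n}$ balls of radius $\varrho_t$. We now move backwards through the grid times.

Consider the pairs for which $p_{t+k_2}$ lies in a given ball of radius $\varrho_{t+k_2}$. Let $P$ be a maximal $\varrho_t$-separated set of the corresponding points $p_t$. The block of letters between the times $t$ and $t+k_2$ is the same for all these pairs. So by \eqref{e:dist},
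\[
 \diam P\le e^{Ck_2}\varrho_t\le\Delta_0e^{t-n}
\]
if $\Delta_1$ is small. In particular, $\#P\le e^{Ck_2}$. We claim that
\begin{equation}\label{e:step}
 \#P\lesssim_{k_0}e^{dk_2}\qquad\text{if $t$ is good.}
\end{equation}

Let $\Lambda\colon\R^{2N+1}\to\R^2$ be the derivative of $(\Phi_1,\Phi_2)$ at some point of $P$, where $\Phi_1,\Phi_2$ belong to the chosen tripod. By condition (a), at this point $|\Phi_a|\lesssim\rho^{k_1}+o(1)$. Since $|q_2|<k_0$, Lemma~\ref{l:tripod} applies if $k_1$ is large. Thus $|\partial_\theta\Phi_1|\gtrsim_{k_0}1$. In case (II), the bounded matrix $\Lambda$ has a $2\times2$ minor of size $\gtrsim_{k_0}1$, so its least singular value is $\gtrsim_{k_0}1$.

Distinct points $p,p'\in P$ satisfy the hypotheses of Lemma~\ref{l:compare} with $\Delta\ge\Delta_1$. So the term $o(1)$ there is negligible for large $n$. The second derivatives of $\Phi_a$ are bounded and $\diam P=o(1)$. Therefore
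\begin{equation}\label{e:cone}
 |\Lambda(p-p')|\lesssim\rho^{k_1}|p-p'|.
\end{equation}
Take $k_1$ large in terms of $k_0$. Then the first coordinate of \eqref{e:cone} gives $|p-p'|\lesssim_{k_0}|b-b'|$. In case (I), this shows that $\#P\le1$. In case (II), it shows that $\diam P\lesssim_{k_0}e^{k_2}\varrho_t$. In that case \eqref{e:cone} also shows that the orthogonal projection onto $\ker\Lambda$ shrinks distances in $P$ by a factor of at most $2$. Since $\dim\ker\Lambda=2N-1$, this proves \eqref{e:step}.

Multiply these bounds over all grid times. Passing from the first grid time to $t_0$ costs one more factor $e^{Ck_2}$. So the points $p_{t_0}$ are covered by
\[
 e^{C\eps n}\cdot(e^{Ck_2})^{1+24\eps n/k_2}\cdot(C_{k_0}e^{dk_2})^{(n-t_0)/k_2}
\]
balls of radius $e^{t_0-n}$. This is at most $e^{d(n-t_0)+C\eps n}$ if $k_2$, and then $n$, are large.
\end{proof}

\section{Absence of resonant lines}\label{s:absence}

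We now prove the regularity theorem on which the main results rest.

\begin{theorem}\label{t:smooth}
Let $\mathbf A$ be dominated, and let $(\mu_\theta)$ be an adapted family. Assume either that $\mathbf A$ is projectively separated and $b$ is any vector with the SSC, or that $\rho<1/2$ and $b$ is a vector with the SSC outside a Lebesgue null set. Then each $\nu_{b,\theta}$ has a density $f(\theta,\cdot)$, where $f$ is bounded and H\"older continuous on $J\times\R$.
\end{theorem}

It suffices to show that $b$ is smooth. Indeed, the function $(\theta,y)\mapsto\nu_{b,\theta}*\psi_n(y)$ has Lipschitz constant $O(e^{2n})$. If it is also $O(e^{-cn})$, then the frequency decomposition converges in a H\"older norm.

\subsection{Projectively separated tuples}
Here the slope at a given time records the preceding letters. By Proposition~\ref{p:rigid}, the end of a word in $\TT_b$ therefore almost determines the whole word.

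Suppose that $b$ is not smooth, and take $B=\{b\}$. By Lemma~\ref{l:nonsmooth}, there is a resonant family as in case (I). Let $X_t=\#\{u^{(t)}:u\in\TT_b\}$. Since $\beta(b)\le1$, Proposition~\ref{p:rigid}(i) and \eqref{e:adapted} give
\begin{equation}\label{e:many}
 X_0=\#\TT_b\gtrsim e^{(\sigma-\eps)n}.
\end{equation}

The sets $g_i(J)$ are disjoint. So by \eqref{e:dist}, if $q$ and $q'$ end in different words of length $j$, then $|g_q(\theta_b)-g_{q'}(\theta_b)|\ge e^{-Cj}$.

Let $t\le(1-\eps)n$ and $t'=\max\{0,\lceil t-c(n-t)\rceil\}$, where $c>0$ is small and independent of $\eps$. Write $u^{(t')}=wu^{(t)}$. Then $w$ is a suffix of $u_{(t)}$ of length $O(c(n-t))$. It is therefore determined by its length together with any ball of radius $e^{t-n}$ which contains $g_{u_{(t)}}(\theta_b)$. By Proposition~\ref{p:rigid}(iii),
\[
 X_{t'}\lesssim ne^{C\eps n}X_t.
\]
Start from $t=\lfloor(1-\eps)n\rfloor$, where $X_t\le e^{C\eps n}$. We reach $t=0$ in $O(\log(1/\eps))$ steps, so $X_0\le e^{C\eps\log(1/\eps)n}$. For small $\eps$ this contradicts \eqref{e:many}. \qed

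\subsection{Typical translations}\label{ss:typical}
In this case Proposition~\ref{p:rigid} will force many cylinders to meet a resonant line in the same relative position. That is an algebraic condition on $b$ which holds only rarely. We need one standard fact about the distribution of slopes.

\begin{lemma}\label{l:frostman}
Suppose that the maps $g_i$ have no common fixed point in $J$. Then there is $c>0$ such that, for every interval $I$ and every $j$,
\[
 \mu\bigl(\{u\in\II^j:g_u(J)\cap I\neq\varnothing\}\bigr)\lesssim(|I|+e^{-j})^c.
\]
\end{lemma}

\begin{proof}
The iterates of $J$ under $g_i$ shrink to a fixed point of $g_i$. So there are two words of some common length $l$ under which the images of $J$ are disjoint.

Reveal $u$ from the end, in blocks of length $l$. If $v$ is the suffix revealed so far, then $\{\theta\in J:g_v(\theta)\in I\}$ has diameter $\lesssim e^{C|v|}|I|$. While this is small enough, one of the two words is excluded as the next block. That word has conditional mass $\gtrsim1$. We can repeat this $c\min\{j,\log(1/|I|)\}-O(1)$ times.
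\end{proof}

Assume that $\rho<1/2$, and that the non-smooth vectors with the SSC have positive Lebesgue measure. Choose the compact set $B$ so that it contains a positive measure set of them. By Egorov's theorem, the limit defining $\beta$ is uniform on a subset of positive measure. Lemma~\ref{l:nonsmooth} and the Borel--Cantelli lemma then give a resonant family as in case (II), in which $B_n$ has measure at least $n^{-2}$.

Choose a small constant $\zeta>0$, and then choose $\eps>0$ much smaller than $\zeta$. Apply Proposition~\ref{p:rigid}, and put
\[
 t=\lfloor n/2\rfloor,\qquad m=\lfloor\zeta n\rfloor,\qquad t'=t-m.
\]
The constants $C,c$ below depend on neither $\zeta$ nor $\eps$. Let $\mathcal V$ be the set of words $w$ such that $qw\in\WW_t$ for some $q\in\WW_{t'}$. These words have length $O(m)$, so $\#\mathcal V\le e^{Cm}$. We will show that $B_n$ has exponentially small measure, which is a contradiction.

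\medskip\noindent\emph{Step 1: removing special slopes.}
For $w,w'\in\mathcal V$, the function
\[
 D_{w,w'}=r_wr_{w'}(g_w-g_{w'})
\]
is a polynomial in $\theta$ of degree at most two. Let $\mathcal R$ be the set of complex roots of those polynomials $D_{w,w'}$ which are not identically zero.

If the $g_i$ have a common fixed point in $J$, put $\mathcal S=\varnothing$. Otherwise, let $\mathcal S$ be the set of $u\in\WW_n$ such that $g_{u_{(t')}}(J)$ comes within $e^{-n/6}$ of $\mathcal R$. Since $\#\mathcal R\le e^{Cm}$, Lemma~\ref{l:frostman} gives $\mu(\mathcal S)\le e^{-cn}$ if $\zeta$ is small.

Apply Proposition~\ref{p:rigid}(iii) at time $0$. For each $u$, the set $\{b:u\in\TT_b\}$ is contained in a finite union of balls of total measure at most $e^{-n+C\eps n}$. By Markov's inequality, outside a set of $b$ of measure $O(e^{-\eps n})$,
\[
 \mu(\TT_b\cap\mathcal S)\le e^{-n-cn+C\eps n}\le\mu(\TT_b)/2.
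\]
We consider only such $b$, and write $\TT_b^*=\TT_b\setminus\mathcal S$ and $\beta=\beta(b)$.

\medskip\noindent\emph{Step 2: there are few rich lines.}
Call $q\in\WW_t$ \emph{rich} if
\[
 \mu(\{v:qv\in\TT_b^*\})\ge e^{-\beta(n-t)-3\eps n}.
\]
In this case we call $T_q^{-1}(\theta_b,y_b)$ a \emph{rich line}. We claim that, outside a further set of $b$ of measure $O(e^{-\eps n})$, the rich lines can be covered by $e^{C\eps n}$ balls of radius $e^{-n/3}$ in $J\times\R$.

For each word $v$ which occurs as $u^{(t)}$, double the balls in Proposition~\ref{p:rigid}(iii), and let $E_v\subset\R^{2N+1}$ be their union. Then $E_v$ has measure at most $e^{-2(n-t)+C\eps n}$. These words $v$ have $\alpha_1(v)\approx e^{t-n}$, so their total mass is $O(1)$. By Fubini's theorem and Markov's inequality, outside a set of $b$ of measure $O(e^{-\eps n})$,
\begin{equation}\label{e:room}
 \sum_v\mu[v]\,\bigl|\{\vartheta:(b,\vartheta)\in E_v\}\bigr|\le e^{-2(n-t)+C\eps n}.
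\end{equation}

Let $q$ be rich, with line $(\vartheta_q,y_q)$. Consider the pairs $(v,\vartheta)$ with $qv\in\TT_b^*$ and $|\vartheta-\vartheta_q|\le e^{t-n}$. Since $\beta\le1$, they contribute at least $e^{-2(n-t)-3\eps n}$ to the left side of \eqref{e:room}. For each such pair, Proposition~\ref{p:rigid}(ii) gives
\[
 |y_q-\eta_\vartheta(\pi_b(v\omega_0))|\lesssim e^{t-n+\eps n}\le e^{-2n/5}.
\]
So two rich words whose lines are $e^{-n/3}$-separated have no pair in common. The claim follows. The same estimate shows that the rich lines lie in a bounded set.

\medskip\noindent\emph{Step 3: there are many rich words.}
By Proposition~\ref{p:rigid}(ii), \eqref{e:tube} and \eqref{e:resonant}, the prefixes of $\TT_b^*$ in $\WW_t$ have mass $\lesssim e^{-\beta t+\eps n}$, and likewise for $t'$. For the same reason, the continuations of any one prefix in $\WW_t$ have mass $\lesssim e^{-\beta(n-t)+2\eps n}$.

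The prefixes which are not rich thus account for mass $\lesssim e^{-\beta n-2\eps n}$ in $\TT_b^*$, which is $o(\mu(\TT_b^*))$. So the rich words have mass $\gtrsim e^{-\beta t-3\eps n}$. Consequently there is $q\in\WW_{t'}$ such that
\[
 \mu(\{w:qw\text{ is rich}\})\gtrsim e^{-\beta m-4\eps n}\ge e^{-m-4\eps n}.
\]
By \eqref{e:adapted}, there are $\gtrsim e^{\sigma m-4\eps n}$ such words $w$.

Write $(\vartheta,y)=T_q^{-1}(\theta_b,y_b)$ and $(g_w(\vartheta),y_w)=T_w^{-1}(\vartheta,y)$. We sort the words $w$ by the ball from Step~2 which contains this line, by the sign of $r_w(\vartheta)$, and by the number of occurrences of each letter. There are at most $e^{C\eps n}$ classes. Since $\eps$ is much smaller than $\zeta$, some class contains a tripod. Any two words $w,w'$ of this tripod satisfy
\begin{equation}\label{e:same}
 |g_w(\vartheta)-g_{w'}(\vartheta)|+|y_w-y_{w'}|\lesssim e^{-n/3}.
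\end{equation}

\medskip\noindent\emph{Step 4: the contraction ratios agree.}
We claim that $|r_w(\vartheta)-r_{w'}(\vartheta)|\lesssim e^{-cn}$.

Suppose first that the $g_i$ have a common fixed point $\theta_*\in J$. Then $r_w(\theta_*)$ is the product of the numbers $r_i(\theta_*)$ over the letters of $w$, so $r_w(\theta_*)=r_{w'}(\theta_*)$. Both $\vartheta$ and $\theta_*$ lie in $g_q(J)$, which has diameter $\lesssim e^{-cn}$. The claim follows.

Otherwise, Step~1 gives $\dist(\vartheta,\mathcal R)\ge e^{-n/6}$. Together with \eqref{e:same}, this yields
\[
 |D'_{w,w'}(\vartheta)|\le2e^{n/6}|D_{w,w'}(\vartheta)|\lesssim e^{-n/6}.
\]
Hence $|g'_w(\vartheta)-g'_{w'}(\vartheta)|\lesssim e^{Cm-n/6}$. By \eqref{e:dist}, $g'_w=\det A_w/r_w^2$. The two determinants are equal, and $r_w(\vartheta)$ and $r_{w'}(\vartheta)$ have the same sign. So $|r_w(\vartheta)-r_{w'}(\vartheta)|\lesssim e^{Cm-n/6}$, which proves the claim if $\zeta$ is small.

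\medskip\noindent\emph{Step 5: an equation for $b$.}
By \eqref{e:equiv},
\[
 \eta_\vartheta(\pi_b(w\omega_0))=y+r_w(\vartheta)\bigl(\eta_{g_w(\vartheta)}(\pi_b\omega_0)-y_w\bigr).
\]
So \eqref{e:same} and Step~4 give $|\Phi_a(b,\vartheta)|\lesssim e^{-cn}$ for $a=1,2$. Consider the quadratic form
\[
 Q(b)=\det\bigl(\pi_b(w_1\omega_0)-\pi_b(w_0\omega_0),\ \pi_b(w_2\omega_0)-\pi_b(w_0\omega_0)\bigr).
\]
It depends only on the tripod, and $Q=\Phi_1\partial_\theta\Phi_2-\Phi_2\partial_\theta\Phi_1$ identically. Thus $|Q(b)|\lesssim e^{-cn}$.

If $\zeta$ is small, then Lemma~\ref{l:tripod} applies, and \eqref{e:minor} gives $|\nabla Q(b)|\ge e^{-Cm}$. So $Q$ has an eigenvalue of modulus $\gtrsim e^{-Cm}$. For such a form, the set of points of $B$ at which $|Q|\lesssim e^{-cn}$ has measure $\lesssim e^{(Cm-cn)/2}$. There are at most $e^{Cm}$ tripods in $\mathcal V$. For small $\zeta$, the union of these sets has exponentially small measure.

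Together with the two sets discarded in Steps 1 and 2, this union covers $B_n$. This contradicts the lower bound $n^{-2}$ and completes the proof of Theorem~\ref{t:smooth}. \qed

\medskip
The theorem also applies to inhomogeneous self-similar measures on the line.

\begin{corollary}
Let $(p_i)_{i\in\II}$ be a probability vector, and suppose that $0<p_i<|\lambda_i|<1/2$ for all $i$. Then for almost every $(d_i)\in\R^N$, the self-similar measure of the maps $x\mapsto\lambda_ix+d_i$ with weights $p_i$ has a H\"older continuous density.
\end{corollary}

\begin{proof}
Take $A_i=\operatorname{diag}(\lambda_i,\delta)$ with $\delta>0$ small, and $J=[-1,1]$. The Bernoulli measure is a constant adapted family. The SSC holds whenever $b_i=(d_i,d_i')$ with each $d_i'$ close to $i$. The measure in question is $\nu_{b,0}$, so the claim follows from Theorem~\ref{t:smooth} and Fubini's theorem.
\end{proof}

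\section{Hausdorff measure, slices and tangents}\label{s:geometry}

Let $1<s<2$, take the adapted family from Lemma~\ref{l:natural}, and let $b$ satisfy the conclusion of Theorem~\ref{t:smooth}. From now on, constants may depend on $b$. Since $f$ is bounded, $Z_t(b)\lesssim e^{-t}$. So by \eqref{e:tube}, for every strip $\Sigma=\eta_\theta^{-1}(I)$ with $\theta\in J$ and $|I|\lesssim e^{-t}$,
\begin{equation}\label{e:strip}
 \sum_{w\in\WW_t,\ T_wK\cap\Sigma\neq\varnothing}\alpha_2(w)^{s-1}\lesssim1.
\end{equation}

The SSC gives $\dist(T_uK,T_{u'}K)\gtrsim\alpha_2(u\wedge u')$ for disjoint cylinders. Therefore, for $x\in K$ and small $r$, there is a word $u$ such that
\begin{equation}\label{e:piece}
 K\cap B(x,r)\subset T_uK,\qquad\alpha_2(u)\approx r.
\end{equation}
By \eqref{e:equiv}, the set $T_u^{-1}B(x,r)$ lies in a strip $\eta_\theta^{-1}(I)$ with $\theta\in J$ and $|I|\lesssim r/\alpha_1(u)$.

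The passage from bounded densities to positive measure is as in \cite{Bar}.

\begin{proof}[Proof of Theorems~\ref{it:typical} and \ref{it:all}]
Let $\bar\mu$ be the image of $\mu$ under $\pi_b$. With $u$ as in \eqref{e:piece},
\begin{equation}\label{e:frostman}
 \bar\mu(B(x,r))\lesssim\mu[u]\,\frac r{\alpha_1(u)}\approx r^s.
\end{equation}
So $\HH^s(K)>0$. On the other hand, $T_uK$ can be covered by $O(\alpha_1(u)/\alpha_2(u))$ balls of radius $\alpha_2(u)$. The sum of the $s$-th powers of these radii is $\lesssim\mu[u]$. Summing over $\WW_t$ and letting $t\to\infty$ gives $\HH^s(K)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:fine}]
Part (i) holds because $f(\theta,\cdot)$ is a continuous density of a measure whose support is $\eta_\theta(K)$.

For (ii), let $\ell=(\theta,y)$. The set $\ell\cap T_wK$ has diameter $\lesssim|\det A_w|/|r_w(\theta)|\approx\alpha_2(w)$. So the upper bound follows from \eqref{e:strip}. For the lower bound, \eqref{e:equiv} and \eqref{e:adapted} give
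\[
 f(\ell)=\sum_{i\in\II}\frac{\mu_\theta[i]}{|r_i(\theta)|}f(T_i^{-1}\ell).
\]
This holds for almost every $y$, and hence for every $y$ by continuity. Therefore
\[
 m_\ell[u]=\frac{\mu_\theta[u]}{|r_u(\theta)|}f(T_u^{-1}\ell)
\]
defines a measure on $\Omega$ of total mass $f(\ell)$. If $m_\ell[u]>0$, then $T_uK$ meets $\ell$. So the image of $m_\ell$ under $\pi_b$ is supported on $K\cap\ell$. Since $m_\ell[u]\lesssim\alpha_2(u)^{s-1}$, it follows from \eqref{e:piece} that this image gives mass $\lesssim r^{s-1}$ to every ball of radius $r$. Hence $\HH^{s-1}(K\cap\ell)\gtrsim f(\ell)$.

For (iii), fix $x\in K$, a small $r>0$ and a time $t$, and let $u$ be as in \eqref{e:piece}. Consider the sets $T_{uw}K$, $w\in\WW_t$, which meet $B(x,r)$. We cover the part of each inside $B(x,r)$ by balls of radius $r\alpha_2(w)\approx\alpha_2(uw)$. There are two cases.

If $\alpha_1(u)e^{-t}\ge r$, then \eqref{e:strip} applies to these words $w$. Each part needs $O(1/\alpha_2(w))$ balls. So the sum of the $s$-th powers of the radii is $\lesssim r^s\sum_w\alpha_2(w)^{s-1}\lesssim r^s$.

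Otherwise, the sets $T_{uw}K$ lie in $B(x,Cr)$. Then the same sum is $\lesssim\sum_w\mu[uw]\lesssim r^s$, by \eqref{e:frostman}.

After rescaling by $1/r$, the radii lie in $[ce^{-Ct},e^{-t}]$, so the number of balls is bounded in terms of $t$. These covers therefore pass to Hausdorff limits. Letting $t\to\infty$, we obtain $\HH^s(F)\lesssim1$ for all $F\in\Tan(K)$.

The same covers show that $\HH^s(K\cap B(x,r))\lesssim r^s$. By the upper density theorem \cite[Theorem~6.2]{Mat}, for $\HH^s$-almost every $x\in K$ there are $r_j\to0$ with $\HH^s(K\cap B(x,r_j))\gtrsim r_j^s$. Along a subsequence, the sets $r_j^{-1}(K-x)\cap B(0,1)$ converge to some $F\in\Tan(K,x)$, and the restrictions of $\HH^s$ to these sets converge weakly. The limit is a non-zero measure on $F$ which gives mass $\lesssim r^s$ to every ball of radius $r$. Hence $\HH^s(F)>0$.
\end{proof}

\end{document}
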